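\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cth}{Cth}
\DeclareMathOperator{\tb}{tb}

\begin{document}
\title{The rank condition and the rigidity of exact Lagrangian endocobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chantraine, Dimitroglou Rizell, Ghiggini and Golovko proved that the exact Lagrangian cobordisms from a Legendrian submanifold to itself are homologically rigid when its Chekanov--Eliashberg algebra has a finite-dimensional representation. We study how far this hypothesis can be relaxed. For knots, representations over an $\F_2$-algebra $R$ force rigidity if and only if $R$ satisfies the rank condition. In all dimensions the rank condition for $R\otimes R^{\op}$ suffices, with a stronger conclusion. Non-acyclicity suffices in no dimension. Our examples also give a knot type with infinitely many non-destabilisable Legendrian representatives.
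\end{abstract}
\maketitle

\section{Introduction}

An \emph{endocobordism} is an exact Lagrangian cobordism from a Legendrian submanifold $\Lambda$ to itself. Its topology depends on which side of the divide between flexibility and rigidity $\Lambda$ lies. Building on Eliashberg and Murphy \cite{EMu}, Dimitroglou Rizell and Golovko \cite{DG1} found endocobordisms of loose spheres with arbitrarily large Betti numbers. Capovilla-Searle and Traynor \cite{CT} found non-orientable ones for stabilised knots. Both papers rule out this behaviour for fillable Legendrians.

The strongest rigidity result we know is due to Chantraine, Dimitroglou Rizell, Ghiggini and Golovko \cite[Theorem 1.6 and Section 9.1]{CDGG}. Suppose that the Chekanov--Eliashberg algebra $\mathcal A(\Lambda)$ has a finite-dimensional representation over a field $\F$, and let $i^\pm\colon\Lambda\to\Sigma$ be the inclusions of the ends of an endocobordism. Then $\Sigma$ and $\Lambda$ have the same Betti numbers over $\F$, the kernels of $i^\pm_*$ meet trivially, and their images span.

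Between the two cases lie the Legendrians whose algebra is not acyclic but has only infinite-dimensional representations. They were discovered by Shonkwiler and Vela-Vick \cite{SV} and by Sivek \cite{Si2}, and they are left open at the end of \cite[Section 9.2]{CDGG}. One would like rigidity to follow from non-acyclicity alone. We show that it does not, and we identify the algebraic condition that matters.

\subsection{Main results}

Let $P$ be a Liouville manifold and $\Lambda\subset P\times\R$ a closed Legendrian submanifold. All rings are unital and non-zero. A ring satisfies the \emph{rank condition} if the identity matrix $I_b$ is never the product of a $b\times a$ and an $a\times b$ matrix with $a<b$. This condition was brought into the subject in \cite{DG2}.

An \emph{augmentation of $\Lambda$ in} an $\F$-algebra $R$ is a unital DGA morphism $\mathcal A(\Lambda;\F)\to(R,0)$. A \emph{representation over} $R$ is an augmentation in $\End_R(V)$, where $V$ is a finitely generated projective generator. For $R=\F$ this is a finite-dimensional representation.

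\begin{Thm}\label{thm:pencil}
Assume that $\Lambda$ has a representation over an $\F$-algebra $R$ such that $R\otimes_\F R^{\op}$ satisfies the rank condition. Then, for every endocobordism $\Sigma$ of $\Lambda$, the map
\[ i^+_*-t\,i^-_*\colon H_\bullet(\Lambda;\F(t))\longrightarrow H_\bullet(\Sigma;\F(t)) \]
is an isomorphism over the field $\F(t)$ of rational functions.
\end{Thm}

This contains the three assertions recalled above. The parameter $t$ is needed, since $i^\pm_*$ need not be isomorphisms \cite[Section 2.3]{DG1}. The theorem also gives more than Betti numbers. Write $\mathbb S[X]$ for the suspension spectrum of $X$ with a disjoint base point.

\begin{Cor}\label{cor:stable}
Assume that, for every prime $p$, the hypothesis of Theorem \ref{thm:pencil} holds over a field of characteristic $p$; an augmentation in $\Z$ suffices. Then $\bigvee^d\mathbb S[\Lambda]\simeq\bigvee^d\mathbb S[\Sigma]$ for some $d\ge1$. In particular $H_\bullet(\Sigma;\Z)\cong H_\bullet(\Lambda;\Z)$, and likewise for $K$-theory and stable homotopy groups.
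\end{Cor}

For knots we determine exactly which coefficient algebras force rigidity.

\begin{Thm}\label{thm:iff}
For an $\F_2$-algebra $R$ the following are equivalent.
\begin{enumerate}
\item $R$ satisfies the rank condition.
\item If a Legendrian knot in $\R^3$ has a representation over $R$, then each of its endocobordisms is diffeomorphic to a cylinder.
\end{enumerate}
\end{Thm}

\subsubsection{Remarks about grading and orientation}
In characteristic two no grading or orientation is assumed. In other characteristics we assume throughout that augmentations vanish on chords of odd degree, that $\Lambda$ and $\Sigma$ are oriented and spin, and that $\Sigma$ induces the chosen structure of $\Lambda$ at both ends.

\subsection{Flexible endocobordisms of non-acyclic Legendrians}

The Leavitt algebra
\[ \LL=\F_2\langle x_1,x_2,y_1,y_2\rangle/(y_ix_j=\delta_{ij},\ x_1y_1+x_2y_2=1) \]
acts on any vector space $V\cong V\oplus V$ over $\F_2$, so it is non-zero. As in \cite{SV}, an augmentation in $\LL$ therefore shows that $\mathcal A(\Lambda)$ is not acyclic. In particular $\Lambda$ is then neither stabilised \cite{Che} nor loose.

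\begin{Thm}\label{thm:knots}
There are Legendrian knots $\Lambda_k\subset\R^3$, $k\ge1$, such that:
\begin{enumerate}
\item all $\Lambda_k$ are smoothly isotopic, and $\tb(\Lambda_{k+1})=\tb(\Lambda_k)-2$;
\item $\Lambda_k$ has an augmentation in $\LL$;
\item $\Lambda_k$ has a non-orientable endocobordism of crosscap genus $4j$ for every $j\ge1$.
\end{enumerate}
\end{Thm}

By \cite{CT} the crosscap genus of a non-orientable endocobordism of a knot is always a multiple of four, so every possible value occurs. To our knowledge these are the first such examples that are not stabilised. In higher dimensions even a grading does not restore rigidity.

\begin{Thm}\label{thm:spheres}
For every $n\ge2$ there is a Legendrian sphere in $\R^{2n+1}$ with an augmentation in $\LL$ which, for every $j\ge 1$, has an endocobordism $\Sigma$ with vanishing Maslov class and $H_1(\Sigma;\Z)\cong\Z^{2j}$.
\end{Thm}

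Non-destabilisable knots with non-maximal $\tb$ appear in \cite{EH,CN,SV}, and by \cite{ELT} their distance from the maximum is unbounded as the knot type varies. Etnyre \cite[Question 5.1]{Et} asks whether, in a fixed knot type, every representative with sufficiently negative $\tb$ destabilises. Parts (1) and (2) of Theorem \ref{thm:knots} give a negative answer.

\begin{Cor}
Some knot type in $\R^3$ has non-destabilisable Legendrian representatives with $\tb\to-\infty$.
\end{Cor}

\subsection{Remarks about the hypotheses}

The hypothesis of Theorem \ref{thm:pencil} holds for many algebras without finite-dimensional modules, such as Weyl algebras in characteristic zero. We do not know a Legendrian that satisfies it and has no finite-dimensional representation.

By Lemma \ref{lem:morita} below, the examples above have representations over \emph{every} $\F_2$-algebra that fails the rank condition. Hence the implication (2)$\Rightarrow$(1) of Theorem \ref{thm:iff} has an analogue in each dimension. For $n\ge2$ and characteristic two, the case we leave open is that of an algebra $R$, should one exist, which satisfies the rank condition while $R\otimes R^{\op}$ does not.

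\section{Preliminary definitions}

\subsection{Exact Lagrangian cobordisms}

Cobordisms are embedded and exact in the sense of \cite[Definition 2.1]{CDGG}: they lie in the symplectisation, are cylindrical at infinity, and carry a primitive of $e^t\alpha$ which is constant on each of the two ends. We write $\Lambda^-\prec\Lambda^+$ if there is a cobordism from $\Lambda^-$ to $\Lambda^+$, and $\Sigma^{\odot k}$ for a $k$-fold concatenation. The set of Reeb chords of a generic $\Lambda$ is $\mathcal R(\Lambda)$.

Legendrian isotopies give cylindrical cobordisms, and a cobordism gives a DGA morphism $\mathcal A(\Lambda^+)\to\mathcal A(\Lambda^-)$ \cite{EHK}. Thus augmentations pass from the negative end to the positive end. This morphism is also defined with twisted coefficients in $\F[\pi_1(\Sigma)]$, not commuting with the chords \cite[Section 8.1]{CDGG}.

Our only other input from Floer theory is the chain-level form of \cite[Theorem 1.1]{CDGG}.

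\begin{Thm}[\cite{CDGG}]\label{thm:cth}
Let $\Sigma$ be a cobordism from $\Lambda^-$ to $\Lambda^+$, and let $\Lambda^-$ have an augmentation in $R$. Put $S=R\otimes_\F R^{\op}$. There is a null-homotopic differential $S$-module $\Cth$ with a subcomplex $C$, free of rank $|\mathcal R(\Lambda^+)|+|\mathcal R(\Lambda^-)|$, such that $\Cth/C=M\otimes_\F S$. Here $M$ is a Morse complex computing $H(\Sigma,\Lambda^-;\F)$.
\end{Thm}

The module is the Cthulhu complex of $\Sigma$ and its positive push-off. See \cite[Section 6.3]{CDGG} for the null-homotopy, Sections 7.3 and 7.4 there for $C$ and the quotient, and Section 8.3 for the coefficients. In the last of these, $R$ is taken finite-dimensional only in order to count dimensions. The differential and the null-homotopy are given by the same finite counts of discs for any $R$.

\subsection{The rank condition}

\begin{Lem}\label{lem:morita}
The rank condition is Morita invariant. If an $\F_2$-algebra $R$ fails it, there is a unital homomorphism $\LL\to\End_R(V)$ for some finitely generated projective generator $V$.
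\end{Lem}

\begin{proof}
Failure means that $R^{a+1}$ is a summand of $R^a$ for some $a$. By iteration, it means that one finitely generated projective module has all others as summands, which is a Morita invariant property. In that case write $R^a\cong R^{2a}\oplus U$. Then $V=R^a\oplus U$ satisfies $V\cong V\oplus V$.
\end{proof}

A \emph{Sylvester rank function} assigns a number $\rk X\ge0$ to every matrix over $R$ so that $\rk0=0$, $\rk1=1$, $\rk(XY)\le\min(\rk X,\rk Y)$, and
\[ \rk\begin{pmatrix}X&Z\\0&Y\end{pmatrix}\ \ge\ \rk\begin{pmatrix}X&0\\0&Y\end{pmatrix}=\rk X+\rk Y. \]
Row and column operations on
$\left(\begin{smallmatrix}YZ&Y\\0&XY\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}Z&Y&0&0\\0&Y&X&Z\end{smallmatrix}\right)$ give
\begin{align}
\rk(XY)+\rk(YZ)&\le\rk Y+\rk(XYZ),\label{eq:frob}\\
\rk(X|Y|Z)+\rk Z&\le\rk(X|Z)+\rk(Y|Z).\label{eq:submod}
\end{align}
Inequality \eqref{eq:submod} also holds for stacked rows. The next lemma is asked as a question by Hung and Li \cite[Question 3.4]{HL}, so we include a proof.

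\begin{Lem}\label{lem:sylvester}
A ring satisfying the rank condition has a Sylvester rank function.
\end{Lem}

\begin{proof}
First, the rank condition passes from a ring $S$ to the Laurent series ring $S((\epsilon))$. Otherwise $XY=\epsilon^pI_b$ over $S[[\epsilon]]$, with $X$ of size $b\times a$ and $a<b$. Reducing modulo $\epsilon^m$ factors $I_{b(m-p)}$ through $S^{am}$, which is impossible for large $m$.

Now suppose that $R$ has no Sylvester rank function. By \cite[Proposition 3.2]{HL} there are $n$ and a chain of matrices $I_{n+1}=A_0,\dots,A_k=I_n$ in which, at each step, either $A_j=UA_{j+1}U'$ or
\[ A_j=\begin{pmatrix}U&0\\0&U'\end{pmatrix},\qquad A_{j+1}=\begin{pmatrix}U&E\\0&U'\end{pmatrix}. \]
We claim that $I_{n+1}=XA_jY$ for some $X,Y$ over an iterated Laurent series ring $S$ of $R$. A step of the first kind preserves this. For a step of the second kind, scaling rows and columns over $S((\epsilon))$ turns $A_{j+1}$ into the matrix $A'$ with $\epsilon E$ in place of $E$. Then $XA'Y\equiv I_{n+1}$ modulo $\epsilon$, so it is invertible. This proves the claim. For $j=k$ it says that some $S$, and hence $R$, fails the rank condition.
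\end{proof}

\subsection{The algebra of a simple front}\label{sec:simple}

Here $\F=\F_2$ and strands are numbered from the top. A front is \emph{simple} if a planar isotopy puts all its right cusps on one vertical line. Its algebra is generated by the crossings and right cusps, and the differential counts embedded discs \cite{Ng}.

At a vertical line, let $D_{ab}$ count the left half-discs bounded by the strands $a<b$, as in \cite{Si1}. Following these half-discs from left to right describes an augmentation in $R$ as a value $c\in R$ for each crossing, subject to three rules.
\begin{itemize}
\item A left cusp adds a direct summand $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ to the strictly upper triangular matrix $D$.
\item At a crossing of the strands $k,k+1$ we require $D_{k,k+1}=0$. Then $D$ becomes $B_k(c)^{-1}DB_k(c)$, where $B_k(c)$ acts on these two strands by $B(c)=\left(\begin{smallmatrix}c&1\\1&0\end{smallmatrix}\right)$.
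\item At a right cusp joining the strands $k,k+1$ we require $D_{k,k+1}=1$.
\end{itemize}
If the entries in the last rule are merely invertible, we get an augmentation of the algebra with a base point at each right cusp. For a knot this gives a \emph{twisted} augmentation, that is, one of the algebra with coefficients in $\F_2[\pi_1(\Lambda)]$ \cite[Section 2]{NR}. The image of the generator of $\pi_1(\Lambda)$ is its \emph{monodromy}. Ordinary augmentations are those with monodromy $1$.

\section{The homology of an endocobordism}

Stacking copies of $\Sigma$ is the strategy of \cite{DG1,CT,CDGG}. An exact sequence only exhibits homology as a subquotient, which the rank condition does not control. The null-homotopy exhibits it as a retract.

\begin{Prop}\label{prop:bound}
In the situation of Theorem \ref{thm:cth}, if $S$ satisfies the rank condition, then
$\dim H(\Sigma,\Lambda^-;\F)\le|\mathcal R(\Lambda^+)|+|\mathcal R(\Lambda^-)|$.
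\end{Prop}

\begin{proof}
Split $\Cth=C\oplus(M\otimes S)$ as a module, and let $\delta\colon M\otimes S\to C$ be the off-diagonal part of the differential. The components of a null-homotopy satisfy
\[ d_Mh'+h'd_M+h''\delta=\mathrm{id}_{M\otimes S},\qquad h''\colon C\to M\otimes S. \]
Choose chain maps $\iota\colon H(M)\to M$ and $\pi\colon M\to H(M)$ over $\F$ with $\pi\iota=\mathrm{id}$. Then $(\pi h'')(\delta\iota)$ is the identity of the free module $H(M)\otimes S$, and it factors through $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pencil}]
By Morita invariance we may replace $R$ by $\End_R(V)$. We may also assume that $\Lambda$ is chord-generic. Proposition \ref{prop:bound} then bounds $\dim H(\Sigma^{\odot k};\F)$ independently of $k$.

The Mayer--Vietoris sequence of $\Sigma^{\odot k}$ shows that the map
\[ T_k\colon H_j(\Lambda;\F)^{k-1}\to H_j(\Sigma;\F)^k \]
has kernel and cokernel of bounded dimension. Comparing dimensions as $k\to\infty$ gives $\dim H_j(\Lambda)=\dim H_j(\Sigma)$.

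Up to signs, $T_k$ is $i^+_*-t\,i^-_*$ acting on polynomials in $t$ of degree at most $k-2$. If this operator killed a non-zero polynomial $v$, the multiples $t^mv$ would make $\ker T_k$ unbounded. So it is injective over $\F(t)$, and hence bijective.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stable}]
Let $G$ be the cone of $i^+-t\,i^-$ on cellular chains over $\Z[t]$, a finite free complex. By Theorem \ref{thm:pencil} and Nakayama's lemma, $G$ is acyclic after localising at the ideal $(p)$, for each prime $p$. So the annihilator of $H(G)$ lies in no $(p)$. Adding finitely many of its elements, multiplied by widely spaced powers of $t$, gives a primitive polynomial $f$ in it.

By a theorem of Skolem, a primitive polynomial takes a unit value at some algebraic integer $\theta$; see \cite{Da}. Then $f(\theta)$ is a unit of $\Z[\theta]\cong\Z^d$, so $G\otimes_{\Z[t]}\Z[\theta]$ is acyclic. Let $\Theta$ be the matrix of multiplication by $\theta$. The map
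\[ I_d\otimes i^+-\Theta\otimes i^-\colon\textstyle\bigvee^d\mathbb S[\Lambda]\to\bigvee^d\mathbb S[\Sigma] \]
is thus a homology isomorphism of finite spectra, and so an equivalence. The last assertion follows from the structure of finitely generated abelian groups.
\end{proof}

\section{Rigidity for knots}

Augmentations in a field produce normal rulings \cite{FI,Sa}, and finite-dimensional representations correspond to rulings of satellites \cite{NR}. We use a version of rulings with real weights.

\begin{Prop}\label{prop:ruling}
If a Legendrian knot has an augmentation in an $\F_2$-algebra satisfying the rank condition, then it has a twisted augmentation in the matrix algebra $\mathrm M_q(\F_2)$ for some $q\ge1$.
\end{Prop}

\begin{proof}
Put the knot in plat position, with $N$ strands and $\nu$ crossings. Let $D_0,\dots,D_\nu$ be the matrices of Section \ref{sec:simple}, and fix a rank function by Lemma \ref{lem:sylvester}. Let $\rho_j(a,b)$ be the rank of the submatrix of $D_j$ with rows $\ge a$ and columns $\le b$. It vanishes for $a\ge b$. Put
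\[ m_j(a,b)=\rho_j(a,b)-\rho_j(a+1,b)-\rho_j(a,b-1)+\rho_j(a+1,b-1). \]

\emph{Step 1: linear constraints.} We claim the following.
\begin{enumerate}
\item[(a)] $m_j\ge0$, and $\sum_am_j(a,b)+\sum_cm_j(b,c)=1$ for every $b$.
\item[(b)] $m_0(2i-1,2i)=m_\nu(2i-1,2i)=1$ for every $i$.
\item[(c)] Let the $j$-th crossing involve the strands $k,k+1$, and put $\rho=\rho_{j-1}$, $\rho'=\rho_j$. Then $\rho(k,k+1)=0$, and $\rho'(a,b)=\rho(a,b)$ whenever $a\ne k+1$ and $b\ne k$. Moreover
\begin{align*}
\rho(k+1,b)+\rho'(k+1,b)&\ge\rho(k,b)+\rho(k+2,b)&&(b>k+1),\\
\rho(a,k)+\rho'(a,k)&\ge\rho(a,k+1)+\rho(a,k-1)&&(a<k).
\end{align*}
\end{enumerate}

Non-negativity in (a) is \eqref{eq:frob}, with $X$ deleting a row and $Z$ a column. Since $D_j$ is conjugate to $D_0$, we can write $D_j=\varphi\psi$ for a split exact sequence
\[ 0\to R^{N/2}\xrightarrow{\varphi}R^N\xrightarrow{\psi}R^{N/2}\to0. \]
Let $\iota$ include the first $b$ coordinates and let $\pi$ project to the others. Then
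\[ b+\rk(\pi\varphi)=\rk(\iota|\varphi)=N/2+\rk(\psi\iota), \]
that is, $\rho_j(1,b)-\rho_j(b+1,N)=b-N/2$. Subtracting the same identity for $b-1$ completes (a).

Part (b) restates the rules at the cusps. In (c), the equalities hold because $D_{k,k+1}=0$ and because the submatrices in question change by invertible operations. The old and the new $k$-th columns together span the columns $k,k+1$, and the old and the new $(k+1)$-st rows together span the rows $k,k+1$. So the inequalities follow from \eqref{eq:submod}.

These finitely many linear constraints on the $\rho_j(a,b)$ have integer coefficients and a real solution. Hence they have a rational solution. From now on $\rho_j$ and $m_j$ denote one, with common denominator $q$.

\emph{Step 2: realisation.} We choose the values of the crossings in $\mathrm M_q(\F_2)$ one at a time, so that the corresponding block submatrices have ranks $q\rho_j(a,b)$. For $j=0$ this holds by (a) and (b).

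For the inductive step, use the notation of (c). View the current matrix as an acyclic differential $d$ on $\F_2^{qN}$, and let $F_a$ be the span of the first $a$ blocks. By Barannikov's normal form \cite{Ba}, there is a basis adapted to this filtration that consists of pairs $(v,dv)$. Exactly $qm(a,b)$ pairs have $v$ at level $b$ and $dv$ at level $a$.

Let $X$ and $Y$ be the sets of basis vectors at levels $k$ and $k+1$. The \emph{type} of such a vector is the level of its partner, which is neither $k$ nor $k+1$. Order the types as
\[ k+2,\ k+3,\ \dots,\ N,\ 1,\ 2,\ \dots,\ k-1. \]
By the equalities in (c), $m$ and $m'$ agree away from the levels $k,k+1$, and they prescribe the same total number of vectors of each type in $X\cup Y$. So we may choose a $q$-element set $Z\subset X\cup Y$ with the types that $m'$ prescribes at level $k$. Replacing $F_k$ by $F_{k-1}+\langle Z\rangle$ produces the ranks $q\rho'$.

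Every initial segment of types contains at most as many vectors of $Z$ as of $Y$. For the segment $\{k+2,\dots,b\}$, the two counts divided by $q$ are $\rho(k,b)-\rho'(k+1,b)$ and $\rho(k+1,b)-\rho(k+2,b)$, so this is the first inequality in (c). For a segment with complement $\{a,\dots,k-1\}$, the counts on the complement divided by $q$ are $\rho'(a,k)-\rho(a,k-1)$ and $\rho(a,k+1)-\rho(a,k)$, so this is the second inequality.

Matching vectors in order therefore gives a bijection $z\mapsto y(z)$ from $Z\cap X$ to $Y\setminus Z$, such that the type of $y(z)$ is not later than that of $z$. Add $y(z)$ to $z$. If both or neither of them are boundaries, also add the partner of $y(z)$ to the partner of $z$. In the only other case $y(z)$ is a boundary and $z$ is not, and nothing more is needed. This defines a chain automorphism $\Phi$ that preserves every $F_a$ with $a\ne k$.

Hence $F'_k=\Phi(F_{k-1}+\langle Z\rangle)$ also produces the ranks $q\rho'$. In addition, it is complementary to $F_k$ in $F_{k+1}/F_{k-1}$. So it is the graph of a matrix $c$ from the $(k+1)$-st block to the $k$-th. We assign $c$ to the crossing.

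After the last crossing, (b) says that the blocks at the right cusps are invertible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iff}]
If $R$ fails the rank condition, then Lemma \ref{lem:morita} and Theorem \ref{thm:knots}, proved in the next section, contradict (2).

Assume (1), and let $\Sigma$ be an endocobordism of a knot $\Lambda$ with a representation over $R$. By Gromov's theorem $\Sigma$ has no closed component. If it were disconnected, one component would fill $\Lambda$ and induce an augmentation in $\F_2$, contradicting Theorem \ref{thm:pencil} in degree zero. So $\Sigma$ is connected. If it is orientable, then $-\chi(\Sigma)=\tb(\Lambda)-\tb(\Lambda)=0$ by \cite{Cha}, and it is a cylinder.

Suppose that $\Sigma$ is non-orientable. Lemma \ref{lem:morita} and Proposition \ref{prop:ruling} give a twisted augmentation with some monodromy $T\in\mathrm{GL}_q(\overline\F_2)$. Every element of this group is a product of squares, because such products include all commutators and all diagonal matrices. For some $g\ge j$,
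\[ \pi_1(\Sigma^{\odot j})=\langle\gamma_-,\gamma_+,a_1,\dots,a_g\mid\gamma_+=\gamma_-a_1^2\cdots a_g^2\rangle, \]
where $\gamma_\pm$ are the ends. For large $j$ there is thus a homomorphism to $\mathrm{GL}_q(\overline\F_2)$ with $\gamma_-\mapsto T$ and $\gamma_+\mapsto1$. Pulling back along the twisted morphism of $\Sigma^{\odot j}$ gives an ordinary augmentation of $\Lambda$ in $\mathrm M_q(\overline\F_2)$. Theorem \ref{thm:pencil} now gives $\dim H_1(\Sigma;\F_2)=1$. This is impossible for a non-orientable surface with two ends.
\end{proof}

\section{Explicit examples of Lagrangian cobordisms}

\subsection{Knots}

We write fronts as words, read from left to right. The letters $\sigma_i$, $l_i$ and $r_i$ denote a crossing, a left cusp and a right cusp on the strands $i,i+1$. Without an index, $l$ and $r$ are cusps on the two lowest strands. Equality of words means Legendrian isotopy. Besides the braid relations we use the Reidemeister moves
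\[ l_{i+1}\sigma_ir_{i+1}=1,\qquad r_{i+1}=\sigma_i\sigma_{i+1}r_i, \]
and the saddle cobordism $r_il_i\prec1$ of \cite{EHK}.

Consider the tangle
\[ L=l\,l\cdot\sigma_3^4\cdot\sigma_1^3\sigma_2^3\cdot\sigma_2\cdot\sigma_3^3\sigma_4^3\cdot\sigma_2\cdot\sigma_3^4\cdot r \]
from one strand to three, and let $\overline L$ be its reflection in a vertical line. For a tangle $w$ on three strands, let $\Lambda[w]$ be the closure of $Lw\overline L$ by two cusps and an arc above the diagram. That arc is strand number $0$. With $\Delta=\sigma_1\sigma_2\sigma_1$, we define
\[ \Lambda_k=\Lambda[\Delta^{2k+1}]. \]

Call the incoming strand $E$, and call the upper and lower branches of the two left cusps $p,p'$ and $q,q'$. The middle column below follows these strands through $L$. The last column is used in part (2).
\[
\begin{array}{l|l|l}
\text{after}&\text{strands}&\text{basis}\\\hline
l\,l&E,\ p,\ p',\ q,\ q'&e,\ b,\ a,\ b',\ a'\\
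\sigma_3^4&E,\ p,\ p',\ q,\ q'&e,\ b,\ b',\ a,\ a'\\
\sigma_1^3\sigma_2^3&p,\ p',\ E,\ q,\ q'&ex_1,\ ex_2,\ \bar b,\ a,\ a'\\
\sigma_2&p,\ E,\ p',\ q,\ q'&ex_1,\ \bar b,\ ex_2,\ a,\ a'\\
\sigma_3^3\sigma_4^3&p,\ E,\ q,\ q',\ p'&ex_1,\ \bar b,\ ex_2x_1,\ ex_2^2,\ \bar a\\
\sigma_2&p,\ q,\ E,\ q',\ p'&ex_1,\ ex_2x_1,\ \bar b,\ ex_2^2,\ \bar a\\
\sigma_3^4&p,\ q,\ E,\ q',\ p'&ex_1,\ ex_2x_1,\ ex_2^2,\ \bar b,\ \bar a
\end{array}
\]

\begin{proof}[Proof of Theorem \ref{thm:knots}(1)]
In $L$, the strand $E$ runs to the third endpoint without cusps, and a second arc joins the first two endpoints. Since $\Delta^{2k+1}$ reverses the three strands, $\Lambda_k$ is a knot. The Maslov potential $(0,1,0)$ on $(p,q,E)$ extends over $L$. It is symmetric, so it extends over $\Lambda_k$.

Rotating a box containing $L$ once about its horizontal axis absorbs a full twist $\Delta^2$, because only one strand leaves the box on the left. So the knot type does not depend on $k$. The middle strand is oriented against the other two, so a full twist adds two positive and four negative crossings. It lowers $\tb$ by two.
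\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:knots}(2)]
Every right cusp but the last joins the two lowest strands, so it can be pulled to the right beneath the diagram. The front is therefore simple. After checking such a cusp we may forget its two rows and columns, since its strands meet no later crossing.

View $D$ as a differential $d$ on a free right $\LL$-module with an ordered basis. A crossing with value $c$ replaces consecutive basis vectors $(f,g)$ by $(fc+g,f)$. The conditions $D_{k,k+1}=0$ hold throughout a block of crossings if $d$ maps the span of the strands in the block into the span of the strands above it.

The matrix $B(0)$ is a transposition and $B(1)^3=1$. So both $\sigma_i$ and $\sigma_i^4$ can realise a transposition. If $yx=1$, then
\[ B(x)B(y)B(x)=\begin{pmatrix}x&1+xy\\0&y\end{pmatrix}=\big(B(y)B(x)B(y)\big)^{-1}. \]
With the values $x_1,y_1,x_1,x_2,y_2,x_2$, the word $\sigma_i^3\sigma_{i+1}^3$ therefore realises
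\[ (e,f,g)\mapsto(ex_1,\ ex_2y_2+fy_1,\ g)\mapsto(ex_1,\ ex_2,\ fy_1+gy_2). \]
In each of these cases the reversed word can realise the inverse change of basis.

After the first three left cusps we have $de=e_0$, $da=b$ and $da'=b'$, where $e_0$ belongs to strand $0$. Put $\bar a=ay_1+a'y_2$ and $\bar b=by_1+b'y_2$. The table shows the basis after each block. Each block satisfies the condition above; for $\sigma_3^3\sigma_4^3$ this uses $b=\bar bx_1$ and $b'=\bar bx_2$. The condition at the right cusp of $L$ is $d\bar a=\bar b$, which holds.

Now $d$ maps the three remaining strands into $e_0\LL$, so any values are allowed on $\Delta^{2k+1}$. Give three copies of $\Delta$ the values $(0,1,0)$ and the others the values $(0,0,0)$. The corresponding matrices have orders three and two, so the basis is unchanged.

The left cusp of $\overline L$ restores the summand $(\bar b,\bar a)$, and we run the table backwards. The last three right cusps require $da'=b'$, $da=b$ and $de=e_0$, which hold.
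\end{proof}

\begin{Lem}\label{lem:saddles}
Let $M=l\sigma_3^2r$, a small meridian on the lowest of three strands. Each of the following is realised by isotopies and one saddle:
\[ \sigma_i\prec\sigma_i^2,\qquad M\sigma_2\prec\sigma_2^3. \]
\end{Lem}

\begin{proof}
The first is well known \cite{EHK}:
\begin{align*}
\sigma_i&=(l_{i+2}\sigma_{i+1}r_{i+2})\,\sigma_i\,(l_{i+2}\sigma_{i+1}r_{i+2})\\
&\prec l_{i+2}\sigma_{i+1}\sigma_i\sigma_{i+1}r_{i+2}=\sigma_i(l_{i+2}\sigma_{i+1}r_{i+2})\sigma_i=\sigma_i^2.
\end{align*}
It gives $r_4=\sigma_3\sigma_4r_3\prec\sigma_3^2\sigma_4r_3=\sigma_3r_4$. Hence
\[ M\sigma_2=l\sigma_3^2\sigma_2r\prec l\sigma_3^2\sigma_2\sigma_3r=l\sigma_2\sigma_3\sigma_2^2r=\sigma_2^3.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:knots}(3)]
Let $M_m=l\,\sigma_m\cdots\sigma_1\sigma_1\cdots\sigma_m\,r$ be the meridian around $m$ strands. The crossings and cusps of $L$ can be pulled through it by Reidemeister moves III and II, so $LM_3=M_1L$. The same moves slide the small meridian $M_1$ along the cusp-free strand $E$, so $M_1L=LM$. Thus
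\begin{equation}\label{eq:paradox} LM_3=LM. \end{equation}
A circle around three strands is isotopic to a circle around one of them. This is the geometric counterpart of $\LL^3\cong\LL$.

Put $J=\sigma_1\sigma_2^2\sigma_1$. One saddle gives
\[ J=l\,\sigma_1\sigma_2\sigma_3\sigma_2\sigma_1\,r=l\,\sigma_3\sigma_2\sigma_1\sigma_2\sigma_3\,r\prec M_3. \]
Since $\Delta=\sigma_1\sigma_2\sigma_1=\sigma_2\sigma_1\sigma_2$, three more saddles give
\[ M\Delta\prec M\sigma_1\Delta=\sigma_1M\Delta\prec\sigma_1\sigma_2^2\Delta\prec J\Delta. \]
Finally $\Delta^{2k+1}=J\Delta w$ with $w=\sigma_1^2\Delta^{2k-2}$. Using \eqref{eq:paradox},
\[ \Lambda_k=\Lambda[J\Delta w]\prec\Lambda[M_3\Delta w]=\Lambda[M\Delta w]\prec\Lambda[J\Delta w]=\Lambda_k. \]
This endocobordism is connected and has $\chi=-4$. By \cite{Cha} it is non-orientable, so its crosscap genus is four. Now concatenate $j$ copies.
\end{proof}

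\subsection{Doubles, surgery and spinning}

We recall three standard constructions. A Legendrian in $J^1\R^n$ is \emph{long} if it agrees with the zero section outside a compact set. A \emph{long cobordism} is trivial outside such a set, and its primitive vanishes there and on both ends.

\subsubsection{Doubles}
Use coordinates $(u,v,\zeta)$ with contact form $d\zeta-v\,du$, and put $s=e^t$. Let $h(u)$ have $0$ as a regular value, with $\{h\ge0\}$ compact. The \emph{double} $\mu(h)$ is the Legendrian with front $\zeta=\pm h^{3/2}$.

Let $h_s$ be a family with $\partial_sh\ge0$, constant for small and for large $s$, such that $0$ is a regular value of $(s,u)\mapsto h_s(u)$. Then
\begin{equation}\label{eq:double}
Z=\big\{w^2=h_s(u),\quad v=\tfrac32w\,\partial_uh,\quad\zeta=w\big(w^2+\tfrac32s\,\partial_sh\big)\big\}
\end{equation}
is an embedded cobordism between the two doubles, with primitive $\frac32s^2w\,\partial_sh$; compare \cite{BST}. It meets the cylinder over a fibre $\{u=u_0,\ \zeta=0\}$ exactly where $h_s(u_0)=0$. The primitive vanishes there, and the intersection is transverse if $\partial_sh>0$.

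The \emph{closure} $\widehat K$ of a long Legendrian $K$ is obtained by inserting it into the lower sheet of $\mu(h)$. Here $\{h\ge0\}$ is a ball, and $h$ is a large constant on a large region. Long cobordisms close up in the same way.

\subsubsection{Surgery}
For the following see also \cite{CLL}.

\begin{Lem}\label{lem:surgery}
Let two cobordisms $Z_0,Z_1$ with disjoint ends meet transversely. Assume that their primitives vanish on all ends and at all intersection points. Then Polterovich surgery \cite{Po}, of either type at each point, can be performed so as to give an embedded exact cobordism.
\end{Lem}

\begin{proof}
Across a small handle the two primitives fail to match by a small constant $\eta$. Before the surgery, move $Z_1$ by the Hamiltonian $\pm\eta\chi$, where $\chi$ is a fixed cut-off function equal to $1$ near the intersection point. For small $\eta$ this creates no intersections, and it shifts the primitive near that point by the required amount.
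\end{proof}

If $Z_0$ and $Z_1$ are graded and a point has index $1$ in $CF(Z_0,Z_1)$ or in $CF(Z_1,Z_0)$, then one of the two surgeries respects the gradings \cite[Lemma 2.13]{Se}.

\subsubsection{Spinning}\label{sec:spin}
Rotating the front of a long $K\subset J^1\R^n$ about a distant hyperplane gives a long Legendrian $K^{(m)}\subset J^1\R^{n+m}$, in which the compact part of $K$ is multiplied by $S^m$. If $\widehat K$ is a circle or a $2$-sphere, then $\widehat{K^{(m)}}$ is a sphere. Long cobordisms and their gradings spin in the same way \cite{Go}. By excision and the K\"unneth formula,
\begin{equation}\label{eq:kunneth}
H_\bullet(\Sigma^{(m)},K_-^{(m)})\cong H_\bullet(\Sigma,K_-)\otimes H_\bullet(S^m).
\end{equation}

The front $S^m$-spin of $\widehat K$ has an augmentation in a ring if $\widehat K$ does \cite[Theorem 1.8]{DG2}. Raising $h$ to fill the hole around the axis gives, by \eqref{eq:double}, a cobordism from this spin to $\widehat{K^{(m)}}$. So an augmentation of $\widehat K$ in $\LL$ gives one of $\widehat{K^{(m)}}$.

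\subsection{Graded endocobordisms of spheres}

\begin{proof}[Proof of Theorem \ref{thm:spheres}]
We start with $n=2$. Let $Q$ be the long knot $L\Delta^3\overline L$ and let $K=Q^{(1)}$. Then $\widehat K$ has an augmentation in $\LL$.

In suitable base coordinates $x$, we have $K=Q\times(-1,1)$ over a strip. Draw the first half twist as three planes $z=c_ix_1$ over $|x_1|<\delta<1$, with $c_1<c_2<c_3$. They belong to $p,q,E$ and have Maslov potentials $0,1,0$. For a point $\xi$ of the strip, use the coordinates
\[ u=y,\qquad v=\xi-x,\qquad\zeta=z-(x-\xi)\cdot y, \]
in which $dz-y\,dx=d\zeta-v\,du$. For $\xi=0$, the part of $K$ in $\{|v|<\delta\}$ consists of the three fibres $\{u=u_i,\ \zeta=0\}$, where $u_i=(c_i,0)$.

\emph{Step 1: a cobordism of links.} Choose an increasing family $h_s$ from $h_-$ to $h_+$, with negative definite Hessians, such that:
\begin{itemize}
\item $\{h_-\ge0\}$ is a small disc centred at $u_3$, and $h_+$ is positive at $u_1,u_2,u_3$;
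\item $\partial_sh>0$ where the zero set crosses the segment $[u_1,u_2]$;
\item $h_s$ is independent of $s$ near the boundary point of the small disc that is farthest from $u_2$.
\end{itemize}
Scale the family so that the cobordism $Z$ of \eqref{eq:double} lies in $\{|v|<\delta\}$. Put $\mu_\pm=\mu(h_\pm)$. Then $Z$ meets $\R\times K$ transversely in two points, over $u_1$ and $u_2$.

At both points $\R\times K$ is tangent to $\langle\partial_t,\partial_v\rangle$. The tangent space of $Z$ stays transverse to this space along the path $\{w=0,\ u\in[u_1,u_2]\}$. So the two indices differ as the potentials of the two sheets do, namely by one. Grade $Z$ so that the indices in $CF(\R\times K,Z)$ are $1$ and $2$. The second point then has index $3-2=1$ in $CF(Z,\R\times K)$. Lemma \ref{lem:surgery} gives a graded long cobordism $\Sigma'$ from $K\sqcup\mu_-$ to $K\sqcup\mu_+$. It consists of two cylinders joined by two tubes.

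\emph{Step 2: the two links are isotopic as graded links.} This is the analogue of \eqref{eq:paradox}. We keep $K$ fixed and move the sphere.

Deform $h_+$ to $\kappa(\lambda^2-|u|^2)$ through small functions with negative definite Hessians that are positive at the $u_i$. On the new double $|v|\le3\kappa^{3/2}\lambda^2$. Keep this bound below $\delta$ and fixed, and let $\lambda$ become large. Over the bounded range that $y$ has on $K$, the two sheets then have heights of order $\pm\kappa^{3/2}\lambda^3$, far above and below $K$.

We may therefore translate $\xi$ along the strip to the left of $L$, where $K$ is the single fibre $u=0$. There we shrink the sphere to a small meridian. The sheet $E$ is the graph of a function $g$. We slide the meridian back along it, using the coordinates associated with $(x,y-dg,z-g)$. After resizing, it is $\mu_-$.

The family $\mu(h_s)$ followed by this isotopy is a loop of Legendrian spheres. Along the loop, the tangent plane of the upper sheet at the maximum of $h$ is always a graph over the $x$-plane. So the loop preserves the grading. The cobordism $Z$ transports gradings as the family $\mu(h_s)$ does, since its upper sheet is a graph over $(s,u)$. Hence the isotopy matches the gradings that $\Sigma'$ induces on its ends.

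\emph{Step 3: connecting the components.} An ambient connected sum $K\#_\eta\mu$ is determined by an isotropic arc $\eta$ from $K$ to $\mu$, together with a Lagrangian line field in its symplectic normal bundle that is compatible with the link at the endpoints. It satisfies $K\sqcup\mu\prec K\#_\eta\mu$ \cite{DR}. By twisting the line field we can arrange that the given gradings extend over the sum. Call such an arc \emph{graded}.

Any two graded arcs give isotopic sums. Indeed, the data at each endpoint form a connected space, so we may assume that the arcs agree near their ends. The complement of the link is a simply connected $5$-manifold, so the arcs are smoothly isotopic relative to their ends. The obstruction to making this a formal isotropic isotopy lies in $\pi_2(S^4,S^3)=0$. The $h$-principle for subcritical isotropic embeddings \cite{EMi} then gives an isotropic isotopy. The two line fields now differ by a Maslov index in $\pi_1(\R P^1)$, which vanishes because both arcs are graded.

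Choose a graded arc from a distant point of $K$ to the stationary part of $\mu_\pm$. By general position it otherwise misses the three-dimensional projection of $\Sigma'$ to $J^1\R^2$. Near $\R\times\eta$ the cobordism is a trivial cylinder with zero primitive, so we can perform the sum at every level.

By Step 2 and the uniqueness just shown, the two ends are isotopic. We obtain a graded long endocobordism $\Sigma$ of the plane $K'=K\#_\eta\mu_-$. It is a cylinder with two tubes attached, and it is orientable because it is graded. Its closure is thus
\[ (\R\times S^2)\,\#\,(S^1\times S^2)\,\#\,(S^1\times S^2). \]

\emph{Step 4: conclusion.} Apply \eqref{eq:double} to $h_s=h_--\tau(s)$, with $\tau$ decreasing from a large constant to $0$. This gives a filling of $\mu_-$ that meets $\R\times K$ once, and Lemma \ref{lem:surgery} shows that $K\prec K\sqcup\mu_-\prec K'$. So $\widehat{K'}$ has an augmentation in $\LL$.

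For $n=2$, take $\widehat{K'}$ and the closure of $\Sigma^{\odot j}$. For $n\ge3$, spin $K'$ and $\Sigma^{\odot j}$ by $S^{n-2}$ before closing up. Section \ref{sec:spin} supplies the augmentation and the grading, and \eqref{eq:kunneth} gives $H_1\cong\Z^{2j}$.
\end{proof}

\end{document}
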